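\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dx}[1]{\,\mathrm{d}#1}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Optimal Sobolev regularity for the two-phase Stefan problem\\ and related degenerate diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We find the optimal exponents for the interior Sobolev regularity of bounded weak solutions of the two-phase Stefan problem, without any assumption on the free boundary. The temperature gradient, so far known to be square integrable, belongs to $L^4$, and to $L^q_tW^{s,q}_x$ whenever $s<\min\{1/q,\,4/q-1\}$. In every dimension $d\geq2$, none of these exponents can be increased. The $L^4$-bound holds for all equations $\partial_tu=\Delta\phi(u)+f$ with $\phi$ Lipschitz and nondecreasing. On the torus, a weak-type version holds for every maximal monotone graph, with a constant independent of the graph. The proofs extend to two phases the method by which the pressure gradient is estimated in the hard-congestion limit.
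\end{abstract}

\noindent\textit{Keywords and phrases.} Two-phase Stefan problem; degenerate diffusion; higher integrability; optimal regularity; mixed derivatives.

\section{Introduction}

We study the regularity of the flux in the diffusion equation
\begin{subequations}
\begin{equation}\label{eq:main}
    \partial_t u=\Delta\theta+f,\qquad \theta=\phi(u),
\end{equation}
where $u=u(x,t)$ is a conserved quantity at $x\in\Omega\subset\R^d$ and time $t$, the source $f$ is bounded, and $\phi$ is nondecreasing. Our main example is
\begin{equation}\label{eq:stefan}
    \phi(u)=k_+(u-L)_+-k_-u_-,\qquad k_\pm,\,L>0,
\end{equation}
\end{subequations}
where $u_\pm=\max\{\pm u,0\}$. This is the two-phase Stefan problem in enthalpy form. Here $u$ is the enthalpy, $\theta$ the temperature, $L$ the latent heat, and $k_\pm$ are the diffusivities of the liquid $\{\theta>0\}$ and of the solid $\{\theta<0\}$.

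Since $\phi$ is constant on $[0,L]$, the heat flux $-\nabla\theta$ jumps across the interface. It can also become unbounded when the topology of the phases changes. Our aim is to find how integrable and how differentiable $\nabla\theta$ is for an arbitrary bounded solution, through all such singularities.

\subsection{Literature review and motivations from applied sciences}

\paragraph{Motivations -- phase transitions.}
Global weak solutions of \eqref{eq:main}--\eqref{eq:stefan} have been available since the 1960s \cite{Kam,Fri}. They satisfy the energy estimates $\nabla\theta\in L^\infty_tL^2_x$ and $\partial_t\theta\in L^2_{x,t}$, and $\theta\in H^1_{\loc}$ even for distributional solutions \cite{KM}. The temperature is continuous \cite{CE,DiB}, with a logarithmic modulus \cite{BKU}. It is Lipschitz if the free boundary is assumed to be a Lipschitz graph \cite{ACS}, but such an assumption cannot be propagated in time. The melting of a ball already produces a singularity \cite{HV,HR}.

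For one phase, singular points are understood in great detail thanks to the parabolic obstacle problem \cite{FRS}. That reduction is lost with two phases. To our knowledge, for $d\geq2$ it was not known whether the flux of a general two-phase solution lies in $L^q_{\loc}$ for any $q>2$.

\paragraph{Motivations -- degenerate diffusion.}
The same questions have been studied intensively for porous medium equations, $\phi(u)=|u|^{m-1}u$. The flux belongs to $L^{2+\varepsilon}_{\loc}$ for a small $\varepsilon>0$, also for signed solutions and for general operators \cite{GS,BDKS}. The optimal Sobolev regularity of $u$ was found in \cite{Gess,GST}. These works use the power structure of $\phi$, and do not apply when $\phi$ is constant on an interval.

\paragraph{The gradient estimate in $\boldsymbol{L^4}$.}
For nonnegative densities with pressure $p=n^\gamma$, one has $\nabla p\in L^4$ uniformly in $\gamma$. This was discovered by Mellet, Perthame and Quir\'os \cite{MPQ}. David and Perthame \cite{DP} gave a more flexible proof, and observed that focusing solutions rule out larger exponents as $\gamma\to\infty$. Our starting point is the paper of David, Santambrogio and Schmidtchen \cite{DSS}, which treats drifts of low regularity and linear diffusion. Their method has two steps.
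\begin{enumerate}
    \item Differentiating the Dirichlet energy of the pressure in time yields a second-order bound in $L^2$, namely on $\iint p|D^2p|^2$.
    \item A Bernstein-type inequality interpolates between this bound and an $L^\infty$-bound, and gives $\nabla p\in L^4$.
\end{enumerate}
The Hessian appears through the identity
\begin{equation}\label{eq:DSS}
    \int|\nabla p|^2\Delta p\dx x=\frac23\int p\,\big(|D^2p|^2-|\Delta p|^2\big)\dx x,
\end{equation}
so the sign of $p$ is essential.

\subsection{Our contribution and summary of the strategy}

\paragraph{Goals of the paper.}
We show that every bounded solution of the two-phase Stefan problem satisfies, locally,
\[
    \nabla\theta\in L^4_{x,t},\qquad \nabla\theta\in L^q_tW^{s,q}_x\quad\text{for }1\leq q<4,\quad 0<s<\min\Big\{\frac1q,\frac4q-1\Big\},
\]
and that these exponents are optimal for $d\geq2$. The threshold $1/q$ is due to regular fronts, and the threshold $4/q-1$ to the melting of a cylinder. In particular, for $d\leq3$ the temperature is H\"older continuous in space at almost every time, although it need not be so at every time.

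\paragraph{Summary of the strategy.}
The argument of \cite{DSS} does not apply as it stands. Consider a smooth interface $\Gamma$, and let $a,b\geq0$ be the slopes of $\theta$ on its two sides. The dissipation of $\int|\nabla\theta|^2$ controls $\int_\Gamma(a+b)(a-b)^2$, whereas a bound on $\int|\theta||D^2\theta|^2$ requires $\int_\Gamma(a^3+b^3)$. These are the same only when one phase is absent.

We keep both steps, but apply the second one to a time primitive $w$ of $\theta$. Up to bounded terms, $\Delta w=u$, and so
\[
    \partial_t^2w=\partial_t\theta,\qquad \nabla\partial_tw=\nabla\theta,\qquad \Delta w=u .
\]
The flux is thus the mixed entry of the space-time Hessian of $w$. The dissipation bounds one diagonal entry in $L^2$, and the enthalpy bounds the other in $L^\infty$. An inequality for mixed derivatives then replaces Bernstein's inequality, and no sign is needed.

For fractional derivatives, we compare $\theta$ with its average $\theta^h$ over a time interval of length $h$. The equation gives $|\Delta\theta^h|\leq C/h$, and convexity gives $\|\nabla(\theta-\theta^h)\|_{L^2}^2\leq Ch$. It remains to optimise in $h$.

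Two ingredients have classical origins. The gain of half a time derivative for gradient flows of convex functionals goes back to Rulla \cite{Rul} and Savar\'e \cite{Sav}. Multiplicative inequalities for mixed derivatives with finite exponents can be found in \cite{BIN}. We prove the local version of the former and the endpoint version of the latter that we need.

\subsection{Outline of the rest of the paper}
The results are stated in Section~\ref{sec:results}, and Section~\ref{sec:prelim} contains the functional inequalities. We prove the $L^4$-bound in Section~\ref{sec:L4} and the fractional estimates in Section~\ref{sec:frac}. Section~\ref{sec:graph} deals with arbitrary monotone graphs, and Section~\ref{sec:sharp} with optimality.

\section{Assumptions and main results}\label{sec:results}

For $y\in\R^d$ we write $D_y^2g(x,t)=g(x+y,t)-2g(x,t)+g(x-y,t)$. The Lebesgue measure of a space-time set $S$ is denoted by $|S|$.

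\subsection{Lipschitz nonlinearities and the Stefan problem}

Let $d\geq1$, let $\Omega\subset\R^d$ be open, and set $Q=\Omega\times(0,T)$. We assume that
\begin{equation}\label{eq:assump}
\begin{gathered}
    \phi:\R\to\R\text{ is nondecreasing and $K$-Lipschitz},\\
    |u|,\,|\theta|,\,|f|\leq M\text{ a.e.\ in }Q,\qquad \text{Eq.~\eqref{eq:main} holds in }\mathcal D'(Q).
\end{gathered}
\end{equation}
No initial or boundary data are prescribed. Since $u$ is bounded, locally Lipschitz functions $\phi$ are covered too. This includes models with any number of phases, and the signed porous medium equation with $m>1$.

\begin{theorem}[$L^4$-estimate on the flux]\label{thm:L4}
Assume \eqref{eq:assump}. For every $Q'\Subset Q$ there is a constant $C=C(d,K,M,Q',Q)$ such that
\[
    \iint_{Q'}|\partial_t\theta|^2\dx x\dx t+\iint_{Q'}|\nabla\theta|^4\dx x\dx t\leq C.
\]
\end{theorem}

For $1\leq q<4$, set
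\[
    s(q):=\min\Big\{\frac1q,\frac4q-1\Big\}.
\]
The two expressions agree at $q=3$.

\begin{theorem}[Fractional differentiability of the flux]\label{thm:frac}
Assume \eqref{eq:assump}, let $\zeta\in C_c^\infty(Q)$, and set $v=\zeta\theta$. Suppose either that $3\leq q<4$, or that $1\leq q<4$ and $\phi$ is given by \eqref{eq:stefan}. Then
\[
    \nabla v\in L^q\big(\R;W^{s,q}(\R^d)\big)\qquad\text{for all }0<s<s(q).
\]
More precisely, for $0<|y|\leq1/2$,
\begin{equation}\label{eq:nikolskii}
    \iint|D_y^2\nabla v|^q\dx x\dx t\leq
    \begin{cases}
        C|y|^{q\,s(q)}, & q\neq3,\\
        C|y|\log(1/|y|), & q=3.
    \end{cases}
\end{equation}
The constant depends only on $d,q,K,M,Q,\zeta$, and on $k_\pm$ when $q<3$.
\end{theorem}

For instance, the Stefan temperature belongs locally to $L^2_tH^{r}_x$ for every $r<3/2$.

\begin{corollary}[H\"older regularity]\label{cor:holder}
Assume \eqref{eq:assump}.
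\begin{enumerate}
    \item[(i)] If $d\leq3$, then $\theta\in L^3_{\loc}(0,T;C^\alpha_{\loc}(\Omega))$ for all $0<\alpha<(4-d)/3$.
    \item[(ii)] Let $d\geq2$ and $0<\alpha<1$. For every $z\in Q$ outside a set of zero $(d-2+4\alpha)$-dimensional parabolic Hausdorff measure, the mean oscillation of $\theta$ on the parabolic cylinder of radius $r$ centred at $z$ is $O(r^\alpha)$ as $r\to0$.
\end{enumerate}
\end{corollary}

\begin{theorem}[Optimality]\label{thm:sharp}
Let $d\geq2$, $f=0$, and let $\phi$ be given by \eqref{eq:stefan}.
\begin{enumerate}
    \item[(i)] There is a bounded solution such that $\nabla\theta\notin L^q_{\loc}(W^{s,q}_{\loc})$ whenever $0<s<1$ and $sq\geq1$.
    \item[(ii)] There is a bounded solution such that $\nabla\theta\notin L^q_{\loc}(W^{s,q}_{\loc})$ whenever $0\leq s<1$ and $(1+s)q>4$. In particular, $\nabla\theta\notin L^q_{\loc}$ for any $q>4$.
\end{enumerate}
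\end{theorem}

For $d\geq2$, these theorems decide every pair $(s,q)\in[0,1)\times[1,\infty)$ except those with $3<q<4$ and $s=4/q-1$. For those pairs we obtain the Nikol'skii estimate \eqref{eq:nikolskii}, but do not decide membership in $L^q_tW^{s,q}_x$.

\subsection{Including stiff laws -- arbitrary monotone graphs}

The constants above depend on $K$. As in \cite{DSS}, one may ask for bounds that survive when the constitutive law becomes infinitely stiff. Let $\Phi:\R\to(-\infty,+\infty]$ be any proper, convex and lower semicontinuous function. On the unit torus, we consider
\begin{equation}\label{eq:graph}
    \partial_tu=\Delta\Sigma,\qquad \Sigma=\theta+V,\qquad \theta\in\partial\Phi(u),
\end{equation}
where $V\in L^\infty(\T^d)$ does not depend on time. If $\Phi$ is the convex indicator function of $[0,1]$, this is a two-phase Hele-Shaw problem with source $\Delta V$.

\begin{theorem}[Uniform bounds]\label{thm:graph}
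Let $u,\theta\in L^\infty(\T^d\times(0,\infty))$ solve \eqref{eq:graph} in the sense of distributions, with $\Sigma\in L^2_{\loc}((0,\infty);H^1(\T^d))$. Let $A$ and $B$ be the essential oscillations of $u$ and $\Sigma$ over $\T^d\times(0,\infty)$. For all $t_0,\lambda>0$ and $y\in\R^d$,
\begin{align*}
    \lambda^4\,\big|\{t>t_0,\ |\nabla\Sigma|>\lambda\}\big|&\leq C_d\,\frac{A^2B^2}{t_0},\\[0.3em]
    \lambda^3\,\big|\{t>t_0,\ |D_y^2\nabla\Sigma|>\lambda\}\big|&\leq C_d\,\frac{A^2B}{t_0}\,|y|,
\end{align*}
where $C_d$ depends only on the dimension.
\end{theorem}

We do not know whether the first bound can be improved to a strong $L^4$-bound that is uniform in $\Phi$.

\section{Preliminaries}\label{sec:prelim}

Throughout this section, $C$ depends only on $d$. We start with the inequality that takes the place of Bernstein's.

\begin{proposition}[Mixed derivatives]\label{prop:mixed}
Let $w\in L^2(\R^{d+1})$ satisfy $\Delta w\in L^2\cap L^\infty$ and $\partial_t^2w\in L^2$. Then
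\begin{equation}\label{eq:mixed}
    \iint|\nabla\partial_tw|^4\dx x\dx t\leq C\,\|\Delta w\|_{L^\infty}^2\iint|\partial_t^2w|^2\dx x\dx t.
\end{equation}
\end{proposition}

\begin{proof}
We use two classical facts \cite[Ch.~IV]{Stein}.
\begin{itemize}
    \item A Fourier multiplier $\mathcal T$ whose symbol is smooth outside the origin and homogeneous of degree zero satisfies $\|\mathcal Tg\|_{BMO}\leq C_{\mathcal T}\|g\|_\infty$ for $g\in L^2\cap L^\infty$.
    \item For $g\in L^2\cap BMO$, the Fefferman--Stein sharp function satisfies $\|g\|_6\leq C\|g^\#\|_6$, $\|g^\#\|_2\leq C\|g\|_2$ and $\|g^\#\|_\infty=\|g\|_{BMO}$.
\end{itemize}
Together they give
\begin{equation}\label{eq:CZ}
    \|\mathcal Tg\|_6^6\leq C_{\mathcal T}\,\|g\|_\infty^4\,\|\mathcal Tg\|_2^2 .
\end{equation}

By homogeneity we may assume $\|\Delta w\|_\infty=1$. Let $(\xi,\omega)$ be the variables dual to $(x,t)$. Since $2|\xi||\omega|\leq|\xi|^2+\omega^2$, we have $\nabla\partial_tw\in L^2$, and
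\begin{equation}\label{eq:symbols}
    \widehat{\nabla\partial_tw}=\frac{\xi}{\omega}\,\widehat{\partial_t^2w}=\frac{\omega\,\xi}{|\xi|^2}\,\widehat{\Delta w}.
\end{equation}
We decompose according to the speed $|\omega|/|\xi|$. Take $\chi\in C_c^\infty((1/2,2))$ with $\chi\geq0$ and $\sum_{m\in\Z}\chi(2^{-m}r)=1$ for $r>0$. Set
\[
    \chi_m:=\chi\Big(\frac{|\omega|}{2^m|\xi|}\Big),\qquad \widehat{F_m}:=\chi_m\,\widehat{\nabla\partial_tw},\qquad a_m:=\big\|\chi_m\widehat{\partial_t^2w}\big\|_2 .
\]
Then $\nabla\partial_tw=\sum_mF_m$ in $L^2$, and $\sum_ma_m^2\leq C\|\partial_t^2w\|_2^2$. The first identity in \eqref{eq:symbols} gives
\begin{equation}\label{eq:F2}
    \|F_m\|_2^2\leq C\,4^{-m}a_m^2 .
\end{equation}
The second one gives $\widehat{F_m}=2^m\sigma(\xi,2^{-m}\omega)\widehat{\Delta w}$, where
\[
    \sigma(\xi,\omega)=\chi\Big(\frac{|\omega|}{|\xi|}\Big)\frac{\omega\,\xi}{|\xi|^2}
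\]
is smooth outside the origin and homogeneous of degree zero. Inequality \eqref{eq:CZ} is invariant under dilations of the time variable. It therefore holds for $\sigma(\xi,2^{-m}\omega)$ with a constant independent of $m$, and
\begin{equation}\label{eq:F6}
    \|F_m\|_6^6\leq C\,2^{4m}\|F_m\|_2^2\leq C\,4^ma_m^2 .
\end{equation}

Fix $n\in\Z$. At most two of the $\chi_m$ are nonzero at each point, so \eqref{eq:F2} yields
\[
    \Big\|\sum_{m>n}F_m\Big\|_2^2\leq C\sum_{m>n}4^{-m}a_m^2 .
\]
By \eqref{eq:F6} and H\"older's inequality,
\[
    \Big\|\sum_{m\leq n}F_m\Big\|_6^6\leq C\Big(\sum_{m\leq n}2^{m/6}\cdot2^{m/6}a_m^{1/3}\Big)^6\leq C\,2^n\sum_{m\leq n}2^ma_m^2 .
\]
Applying Chebyshev's inequality to both parts, we find
\[
    2^{4n}\big|\{|\nabla\partial_tw|>2^n\}\big|\leq C\sum_{m>n}4^{n-m}a_m^2+C\sum_{m\leq n}2^{m-n}a_m^2 .
\]
Summing over $n\in\Z$ gives \eqref{eq:mixed}.
\end{proof}

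Next, we recall some elliptic estimates. The interior gradient bound
\begin{equation}\label{eq:interior}
    |\nabla b(x)|\leq C\Big(r^{-1}\osc_{B_r(x)}b+r\,\|\Delta b\|_{L^\infty(B_r(x))}\Big)
\end{equation}
implies, for bounded $b$ on $\R^d$ or $\T^d$,
\begin{equation}\label{eq:landau}
    \|\nabla b\|_\infty^2\leq C\,(\osc b)\,\|\Delta b\|_\infty .
\end{equation}
Let $\mathcal N$ be the fundamental solution of the Laplacian. The kernel $D_y^2\nabla\mathcal N$ is locally integrable and is $O(|x|^{-d-1})$ at infinity. By scaling, its $L^1$-norm is at most $C|y|$. If $b$ is compactly supported or periodic, then $D_y^2\nabla b=(D_y^2\nabla\mathcal N)*\Delta b$. Hence
\begin{equation}\label{eq:zygmund}
    \|D_y^2\nabla b\|_\infty\leq C|y|\,\|\Delta b\|_\infty,\qquad \|D_y^2\nabla b\|_1\leq C|y|\,\|\Delta b\|_{\mathcal M},
\end{equation}
where $\|\cdot\|_{\mathcal M}$ is the total mass of a measure. These bounds also hold with space-time norms, since the convolution acts only in $x$.

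\begin{lemma}[Splitting]\label{lem:split}
Let $v$ be defined on $\R^d\times J$ or $\T^d\times J$, where $J$ is an interval. Suppose that for every $h>0$ we can write $v=a_h+b_h$, where $b_h$ is compactly supported or periodic in $x$, and
\[
    \|\nabla a_h\|_{L^2_{x,t}}^2\leq\mathcal Eh,\qquad \|\Delta b_h\|_{L^\infty_{x,t}}\leq\frac Ah,\qquad \osc b_h\leq B .
\]
Then, for all $\lambda>0$ and $y\in\R^d$,
\[
    \big|\{|\nabla v|>\lambda\}\big|\leq C\,\frac{\mathcal EAB}{\lambda^4},\qquad \big|\{|D_y^2\nabla v|>\lambda\}\big|\leq C\,\frac{\mathcal EA|y|}{\lambda^3}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:landau}, the choice $h=CAB/\lambda^2$ with $C$ large ensures $|\nabla b_h|\leq\lambda/2$. The first set is then contained in $\{|\nabla a_h|>\lambda/2\}$, which has measure at most $4\mathcal Eh/\lambda^2$.

By \eqref{eq:zygmund}, the choice $h=CA|y|/\lambda$ ensures $|D_y^2\nabla b_h|\leq\lambda/2$. We conclude in the same way, since $\|D_y^2\nabla a_h\|_2\leq4\|\nabla a_h\|_2$.
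\end{proof}

Finally, for $h\neq0$ of either sign, we set
\[
    \delta_hg(t):=g(t+h)-g(t),\qquad g^h(t):=\frac1h\int_t^{t+h}g(s)\dx s,\qquad g^0:=g .
\]
Then $\partial_tg^h=\delta_hg/h$, the adjoint of $g\mapsto g^h$ is $g\mapsto g^{-h}$, and
\begin{equation}\label{eq:steklov}
    \|g^h-g\|_{L^2_{x,t}}\leq|h|\,\|\partial_tg\|_{L^2_{x,t}} .
\end{equation}
We use \eqref{eq:steklov} locally as well, with a slightly larger time interval on the right-hand side.

\section{Integrability of the flux}\label{sec:L4}

In this section and the next we assume \eqref{eq:assump}. Constants may depend on $d,K,M,Q$ and on the cut-off functions. We take $0<|h|\leq h_0$, where $h_0\leq 1$ is so small that all time shifts of the supports stay in a compact subset of $Q$. Averaging \eqref{eq:main} in time gives
\begin{equation}\label{eq:averaged}
    \Delta\theta^h=\partial_tu^h-f^h=\frac{\delta_hu}{h}-f^h .
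\end{equation}
Thus $\Delta\theta^h$ and $\partial_t\theta^h$ are bounded for fixed $h$. By elliptic regularity $D^2\theta^h\in L^2_{\loc}$, which justifies the integrations by parts below.

The first step is the dissipation of the Dirichlet energy. The resulting bound is classical, see \cite{KM} for the Stefan problem. We prove it under our assumptions.

\begin{lemma}[$\nabla\theta,\partial_t\theta\in L^2_{\loc}$]\label{lem:energy}
For every $\zeta\in C_c^\infty(Q)$ with $0\leq\zeta\leq1$,
\[
    \|\zeta^2\partial_t\theta\|_{L^2}+\|\zeta\nabla\theta\|_{L^2}\leq C.
\]
\end{lemma}

\begin{proof}
Set $X:=\|\zeta^2\partial_t\theta^h\|_{L^2}$ and $Y:=\|\zeta\nabla\theta^h\|_{L^2}$. Both are finite. The assumption on $\phi$ gives $(\delta_h\theta)^2\leq K\,\delta_hu\,\delta_h\theta$. By \eqref{eq:averaged},
\begin{align*}
    X^2&\leq K\iint\zeta^4\,\partial_t\theta^h\,(\Delta\theta^h+f^h)\dx x\dx t\\
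    &=K\iint\frac12|\nabla\theta^h|^2\,\partial_t\zeta^4-\partial_t\theta^h\,\nabla\theta^h\cdot\nabla\zeta^4+\zeta^4f^h\partial_t\theta^h\dx x\dx t\\
    &\leq C\,(Y^2+XY+X).
\end{align*}
Using \eqref{eq:averaged} once more, and integrating by parts in time,
\begin{align*}
    Y^2&=\iint\frac12(\theta^h)^2\Delta\zeta^2-\zeta^2\theta^h\Delta\theta^h\dx x\dx t\\
    &=\iint\frac12(\theta^h)^2\Delta\zeta^2+u^h\,\partial_t(\zeta^2\theta^h)+\zeta^2\theta^hf^h\dx x\dx t\leq C\,(1+X).
\end{align*}
Therefore $X^2\leq C(1+X)^{3/2}$. It follows that $X$ and $Y$ are bounded independently of $h$, and we let $h\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:L4}}

Fix $\rho\in C_c^\infty(0,T)$ with $\rho\geq0$ and $\int\rho=1$, and define
\[
    w(x,t):=\int_0^T\rho(s)\int_s^t\theta(x,r)\dx r\dx s .
\]
Then $\partial_tw=\theta$ and $|w|\leq TM$. Applying the same operation to \eqref{eq:main}, we obtain
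\[
    \Delta w=u-\int_0^T\rho(s)\,u(\cdot,s)\dx s-\int_0^T\rho(s)\int_s^tf(\cdot,r)\dx r\dx s .
\]
Hence $|\Delta w|\leq(2+T)M$, and $\nabla w$ is locally bounded by \eqref{eq:interior}.

Let $\zeta\in C_c^\infty(Q)$ be equal to $1$ in a neighbourhood of $\overline{Q'}$. We have
\begin{align*}
    \Delta(\zeta w)&=\zeta\Delta w+2\nabla\zeta\cdot\nabla w+w\Delta\zeta,\\
    \partial_t^2(\zeta w)&=\zeta\,\partial_t\theta+2\theta\,\partial_t\zeta+w\,\partial_t^2\zeta .
\end{align*}
The first function is bounded by $C$ in $L^\infty$. The second is bounded by $C$ in $L^2$, by Lemma~\ref{lem:energy}. Proposition~\ref{prop:mixed} now gives $\|\nabla\partial_t(\zeta w)\|_{L^4}\leq C$. Since $\nabla\partial_t(\zeta w)=\nabla\theta$ on $Q'$, the proof is complete. \qed

\section{Fractional differentiability of the flux}\label{sec:frac}

The next lemma is a local form of the half-derivative estimate of \cite{Rul,Sav}.

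\begin{lemma}[Half a time derivative for $\nabla\theta$]\label{lem:half}
For every nonnegative $\eta\in C_c^\infty(Q)$ and $0<h\leq h_0$,
\[
    \iint\eta\,|\nabla(\theta-\theta^h)|^2\dx x\dx t\leq Ch .
\]
\end{lemma}

\begin{proof}
Let $\Phi(u):=\int_0^u\phi$, which is convex. For $|h|\leq h_0$, including $h=0$, define
\begin{align*}
    I(h)&:=\iint\eta\,\nabla\theta\cdot\nabla\theta^h\dx x\dx t,\\
    R(h)&:=\iint\Phi(u)\,(\partial_t\eta)^{-h}+f\,(\eta\theta)^{-h}+\theta^h\,\nabla\cdot(\theta\nabla\eta)\dx x\dx t .
\end{align*}
By Lemma~\ref{lem:energy}, the function $I$ is continuous at $0$. By the same lemma and \eqref{eq:steklov},
\begin{equation}\label{eq:R}
    |R(h)-R(0)|\leq C|h| .
\end{equation}
For $h\neq0$, we test \eqref{eq:averaged} with $\eta\theta$ and get
\[
    I(h)=\iint-\eta\,\theta\,\frac{\delta_hu}{h}+f\,(\eta\theta)^{-h}+\theta^h\,\nabla\cdot(\theta\nabla\eta)\dx x\dx t .
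\]
Since $-\iint\eta\,\delta_h\Phi(u)/h=\iint\Phi(u)(\partial_t\eta)^{-h}$, this can be written as
\[
    I(h)-R(h)=\frac1h\iint\eta\,\big(\delta_h\Phi(u)-\theta\,\delta_hu\big)\dx x\dx t .
\]
The integrand is nonnegative by convexity, so $I(h)-R(h)$ has the sign of $h$. Letting $h\uparrow0$ gives $I(0)\leq R(0)$. For $h>0$ we deduce from \eqref{eq:R} that
\[
    I(0)-I(h)\leq R(0)-R(h)\leq Ch .
\]
Moreover, Jensen's inequality gives
\[
    \iint\eta\,|\nabla\theta^h|^2\dx x\dx t\leq\iint\eta^{-h}|\nabla\theta|^2\dx x\dx t\leq I(0)+Ch .
\]
Expanding the square, we obtain $\iint\eta|\nabla(\theta-\theta^h)|^2\leq2\,(I(0)-I(h))+Ch\leq Ch$.
\end{proof}

The range $q<3$ needs one more property, which is well known for the Stefan problem.

\begin{lemma}[$\Delta\theta$ is a measure]\label{lem:measure}
If $\phi$ is given by \eqref{eq:stefan}, then $\|\Delta(\zeta\theta)\|_{\mathcal M}\leq C$ for every $\zeta\in C_c^\infty(Q)$. Here $C$ also depends on $k_\pm$.
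\end{lemma}

\begin{proof}
Let $H_\varepsilon(s):=\min\{s_+/\varepsilon,1\}$, and let $\eta\in C_c^\infty(Q)$ be nonnegative. By Lemma~\ref{lem:energy}, $\psi:=\eta H_\varepsilon(\theta)$ belongs to $H^1(Q)$ and is an admissible test function. Both $\psi$ and $\partial_t\psi$ vanish a.e.\ on $\{\theta\leq0\}$, while $u=L+\theta/k_+$ on $\{\theta>0\}$. Hence
\[
    -\iint u\,\partial_t\psi\dx x\dx t=-\iint\Big(L+\frac{\theta}{k_+}\Big)\partial_t\psi\dx x\dx t=\frac1{k_+}\iint\psi\,\partial_t\theta\dx x\dx t .
\]
We test \eqref{eq:main} with $\psi$, discard the nonnegative term $\eta H_\varepsilon'(\theta)|\nabla\theta|^2$, and let $\varepsilon\to0$. This gives
\[
    \Delta\theta_+\geq-\frac{|\partial_t\theta|}{k_+}-|f|\qquad\text{in }\mathcal D'(Q).
\]
The right-hand side is in $L^1_{\loc}$. Thus $\Delta\theta_+$ is a measure, and its local mass is bounded by testing with a cut-off function. The same argument applies to $\theta_-$. Finally, $\Delta(\zeta\theta)-\zeta\Delta\theta$ is bounded in $L^1$.
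\end{proof}

\subsection{Proof of Theorem~\ref{thm:frac}}

We apply Lemma~\ref{lem:split} to $v=\zeta\theta$. For $0<h\leq h_0$, take
\[
    b_h=\zeta\theta^h,\qquad a_h=\zeta(\theta-\theta^h).
\]
Lemma~\ref{lem:half} with $\eta=\zeta^2$, together with \eqref{eq:steklov}, gives $\|\nabla a_h\|_2^2\leq Ch$. By \eqref{eq:averaged} we have $|\Delta\theta^h|\leq C/h$. Then \eqref{eq:interior} gives $|\nabla\theta^h|\leq C/h$ on the support of $\zeta$. Therefore $|\Delta b_h|\leq C/h$, and clearly $|b_h|\leq C$. For $h>h_0$, we take $b_h=0$ and $a_h=v$.

Let $m(\lambda):=|\{|D_y^2\nabla v|>\lambda\}|$. Using Lemma~\ref{lem:split} and the compact support of $v$, we find
\begin{equation}\label{eq:distribution}
    m(\lambda)\leq C\min\big\{1,\ |y|\lambda^{-3},\ \lambda^{-4}\big\}.
\end{equation}
We insert this in the formula $\iint|D_y^2\nabla v|^q=q\int_0^\infty\lambda^{q-1}m(\lambda)\dx\lambda$ and distinguish three cases.

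If $3<q<4$, we split the integral at $\lambda=1/|y|$ and obtain
\[
    \int_0^\infty\lambda^{q-1}m(\lambda)\dx\lambda\leq C|y|\int_0^{1/|y|}\lambda^{q-4}\dx\lambda+C\int_{1/|y|}^\infty\lambda^{q-5}\dx\lambda\leq C|y|^{4-q}.
\]

If $q=3$, we split it at $|y|^{1/3}$ and at $1/|y|$. The three bounds in \eqref{eq:distribution} contribute $C|y|$, $C|y|\log(1/|y|)$ and $C|y|$, respectively.

If $1\leq q<3$ and $\phi$ is given by \eqref{eq:stefan}, then Lemma~\ref{lem:measure} and \eqref{eq:zygmund} give $\|D_y^2\nabla v\|_1\leq C|y|$. This is the claim for $q=1$. It also implies $m(\lambda)\leq C|y|\min\{\lambda^{-1},\lambda^{-3}\}$, so the integral is at most $C|y|$ for $1<q<3$.

This proves \eqref{eq:nikolskii}. For $0<s<1$, an equivalent norm on $W^{s,q}(\R^d)$ is \cite[\S2.5.12]{Tri}
\[
    \Big(\|g\|_q^q+\int_{|y|<1/2}|y|^{-d-sq}\,\|D_y^2g\|_q^q\dx y\Big)^{1/q}.
\]
Since $\nabla v\in L^q$ by Theorem~\ref{thm:L4}, the Sobolev regularity follows for every $s<s(q)$. \qed

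\begin{proof}[Proof of Corollary~\ref{cor:holder}]
Statement (i) follows from Theorem~\ref{thm:frac} with $q=3$, since $W^{1+s,3}$ embeds in $C^\alpha$ for $0<\alpha<\min\{1,1+s-d/3\}$.

For (ii), let $\mu:=(|\nabla\theta|^4+|\partial_t\theta|^2)\dx x\dx t$, and let $Q_r$ be the parabolic cylinder of radius $r$ centred at $z$. By the Poincar\'e and H\"older inequalities, the mean oscillation of $\theta$ on $Q_r$ is at most
\[
    C\fint_{Q_r}\big(r|\nabla\theta|+r^2|\partial_t\theta|\big)\leq C\big(r^{2-d}\mu(Q_r)\big)^{1/4}+C\big(r^{2-d}\mu(Q_r)\big)^{1/2}.
\]
The measure $\mu$ has a locally integrable density, and $0<d-2+4\alpha<d+2$. By the usual Vitali covering argument, $\mu(Q_r)=o(r^{d-2+4\alpha})$ outside a set of zero $(d-2+4\alpha)$-dimensional parabolic measure.
\end{proof}

\begin{remark}
The proofs of Theorem~\ref{thm:L4}, and of Theorem~\ref{thm:frac} for $q\geq3$, use no maximum principle. They only compare values of $u$ at the same point and at different times. They therefore apply to heterogeneous media, with $\phi(x,u)$ merely measurable in $x$. They also apply to bounded solutions of systems $\partial_tu=\Delta\nabla\Phi(u)$ with $\Phi$ convex and $\nabla\Phi$ Lipschitz.
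\end{remark}

\section{Including stiff laws}\label{sec:graph}

On the torus no spatial cut-off is needed. The Lipschitz constant then disappears from the argument of Lemma~\ref{lem:half}.

\subsection{Proof of Theorem~\ref{thm:graph} -- uniform results in $\Phi$}

Define
\[
    E(t):=\int_{\T^d}|\nabla\Sigma|^2\dx x,\qquad P(t):=\int_{\T^d}\Phi(u)+Vu\dx x .
\]
The function $P$ is bounded, because $u$, $V$ and the subgradient $\theta$ are bounded. As before, $\Delta\Sigma^h=\delta_hu/h$, and so
\begin{equation}\label{eq:lapSigma}
    \|\Delta\Sigma^h\|_\infty\leq\frac A{|h|},\qquad \osc\Sigma^h\leq B .
\end{equation}

\paragraph{Decay of the Dirichlet energy.}
Since $\delta_h\Sigma=\delta_h\theta$ and $\partial\Phi$ is monotone,
\[
    \frac{\mathrm d}{\mathrm dt}\int_{\T^d}\frac{|\nabla\Sigma^h|^2}{2}\dx x=-\frac1{h^2}\int_{\T^d}\delta_hu\,\delta_h\theta\dx x\leq0 .
\]
Letting $h\to0$, we see that $E$ agrees a.e.\ with a nonincreasing function. We work with its right-continuous representative.

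\paragraph{Convexity.}
For $h\neq0$ and a.e.\ $t>\max\{0,-h\}$,
\begin{equation}\label{eq:convexity}
    h\int_{\T^d}\nabla\Sigma\cdot\nabla\Sigma^h\dx x=-\int_{\T^d}\Sigma\,\delta_hu\dx x\geq P(t)-P(t+h).
\end{equation}
Dividing by $h<0$ and letting $h\uparrow0$ gives $E\leq-P'$ in the sense of distributions. Hence $P(t)-P(t+h)\geq hE^h(t)$ for $h>0$ and a.e.\ $t$. Returning to \eqref{eq:convexity}, we get
\begin{equation}\label{eq:two}
    E^h(t)\leq\int_{\T^d}\nabla\Sigma\cdot\nabla\Sigma^h\dx x=-\frac1h\int_{\T^d}\Sigma\,\delta_hu\dx x\leq\frac{AB}{h}.
\end{equation}
In the last step we used that $\delta_hu$ has zero mean, so that a constant can be subtracted from $\Sigma$. Thus $\int_t^{t+h}E\leq AB$. Since $E$ is nonincreasing, it follows that $E(t_0)\leq AB/t_0$.

\paragraph{Conclusion.}
By Jensen's inequality, $\int|\nabla\Sigma^h|^2\dx x\leq E^h$. Together with the first inequality in \eqref{eq:two}, this gives
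\[
    \int_{\T^d}|\nabla(\Sigma-\Sigma^h)|^2\dx x\leq E(t)-2E^h(t)+E^h(t)\leq E(t)-E(t+h).
\]
Integrating in time, we obtain for every $h>0$
\[
    \int_{t_0}^\infty\!\!\int_{\T^d}|\nabla(\Sigma-\Sigma^h)|^2\dx x\dx t\leq\int_{t_0}^{t_0+h}E\dx t\leq\frac{AB}{t_0}\,h .
\]
In view of \eqref{eq:lapSigma}, Lemma~\ref{lem:split} applies with $b_h=\Sigma^h$ and $\mathcal E=AB/t_0$. \qed

\section{Optimality of the exponents}\label{sec:sharp}

We use nonnegative solutions, for which $k_-$ plays no role. After rescaling $t$ and $\theta$, we may assume $k_+=1$, so that $\theta=(u-L)_+$.

\subsection{Proof of Theorem~\ref{thm:sharp}(i) -- a planar front}

On a bounded cylinder that meets $\{x_1=t\}$, take
\[
    u=L\,e^{t-x_1}\mathbf 1_{\{x_1<t\}},\qquad \theta=L\,(e^{t-x_1}-1)_+ .
\]
Then $\partial_{x_1}\theta=-u$, so $\Delta\theta=-\partial_{x_1}u=\partial_tu$. The flux has a jump across a hyperplane. It therefore does not belong to $W^{s,q}_{\loc}$ when $sq\geq1$. \qed

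\subsection{Proof of Theorem~\ref{thm:sharp}(ii) -- a melting disc}

Precise asymptotics for melting discs are obtained in \cite{HV,HR}. We need much less, and give a direct argument. It suffices to treat $d=2$, since the solution can be extended as a function independent of $x_3,\dots,x_d$.

Let $u$ be the weak solution of \eqref{eq:main} in $B_1\times(0,\infty)$ with $f=0$, $u(\cdot,0)=0$, and $\theta=1$ on $\partial B_1$. We use the following standard facts. This solution exists, is unique, is weakly continuous in time, and obeys the comparison principle \cite{Kam,Fri}. Moreover, $\theta$ is continuous in the interior \cite{CE}.

By uniqueness and comparison, $u$ is radial, nondecreasing in time, and $0\leq u\leq L+1$. Since $\Delta\theta=\partial_tu\geq0$, each $\theta(\cdot,t)$ is subharmonic, and hence nondecreasing in $|x|$. In the open set $\{\theta>0\}$, the function $\theta$ solves the heat equation.

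Let $T_*:=\inf\{t>0:\ \theta(0,t)>0\}$. For $t>T_*$ we have $\theta>0$, and so $u>L$, throughout $B_1$. Since $u(t)\rightharpoonup0$ as $t\to0$, it follows that $T_*>0$. By weak continuity, $u(T_*)\geq L$ if $T_*$ is finite. To see that it is, note that $w=\int_0^t\theta$ satisfies $\Delta w=u\leq L+1$ in $B_1$ and $w=t$ on $\partial B_1$. Thus $w(0,t)\geq t-(L+1)/4$, which is positive for large $t$.

For $0<t<T_*$, set
\[
    \tau:=T_*-t,\qquad R(t):=\sup\{r<1:\ \theta(\cdot,t)=0\text{ on }\overline{B_r}\}.
\]
In $B_{R(t)}\times(0,t)$ we have $\theta=0$, and hence $\partial_tu=0$. Therefore $u(\cdot,t)=0$ in $B_{R(t)}$.

\begin{proposition}\label{prop:disc}
Let $0<\alpha<1$, $\alpha q>2$, and $0<r_0<1$. Set
\[
    N(t):=\sup_{0<|x|\leq r_0}\frac{\theta(x,t)}{|x|^\alpha}.
\]
Then $N\notin L^q(t_1,T_*)$ for any $0<t_1<T_*$.
\end{proposition}

\begin{proof}
Suppose that $N\in L^q(t_1,T_*)$. We first show that the disc is small on the parabolic scale. We then show that a small disc cannot keep the temperature small.

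\emph{Step 1: $R(t)=o(\sqrt\tau)$.} Let $t_1<t<T_*$ and $r:=\min\{R(t),r_0\}$. If $r>0$, choose a nonnegative $\eta\in C_c^\infty(B_r)$ with $\int\eta=r^2$ and $|\Delta\eta|\leq Cr^{-2}$. Then
\[
    Lr^2\leq\int\big(u(T_*)-u(t)\big)\eta\dx x=\int_t^{T_*}\!\!\int\theta\,\Delta\eta\dx x\dx s\leq Cr^\alpha\int_t^{T_*}N\dx s\leq Cr^\alpha\tau^{1-1/q}.
\]
Hence $r\leq C\tau^{(1-1/q)/(2-\alpha)}$. The exponent exceeds $1/2$ precisely because $\alpha q>2$.

\emph{Step 2: a lower barrier.} For $0<\kappa<1$, let $\varepsilon(\kappa)$ be the first Dirichlet eigenvalue of $-\Delta+\frac12z\cdot\nabla$ on the annulus $\{\kappa<|z|<1/\kappa\}$, and let $\psi>0$ be its eigenfunction. We have
\[
    \varepsilon(\kappa)=\inf_{g\in H^1_0\setminus\{0\}}\frac{\int|\nabla g|^2e^{-|z|^2/4}\dx z}{\int g^2e^{-|z|^2/4}\dx z}\longrightarrow0\qquad\text{as }\kappa\to0 .
\]
Indeed, points have zero capacity in the plane, so we can test with a function that equals $1$ except for a logarithmic cut-off near the origin and a standard cut-off at infinity. We fix $\kappa$ such that $\varepsilon:=\varepsilon(\kappa)<\alpha/2-1/q$.

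The function $\tau^\varepsilon\psi(x/\sqrt\tau)$ solves the heat equation in the region
\[
    \kappa\sqrt\tau<|x|<\sqrt\tau/\kappa,\qquad 0<\tau<\tau_0,
\]
and vanishes on its lateral boundary. By Step 1, if $\tau_0$ is small, then $\theta$ is positive on every closed time section of this region with $0<\tau\leq\tau_0$. In particular it is caloric there. By the maximum principle, $\theta\geq c\,\tau^\varepsilon\psi(x/\sqrt\tau)$ for some $c>0$.

Evaluating at $|x|=\sqrt\tau$, we get $N(t)\geq c'\tau^{\varepsilon-\alpha/2}$ with $c'>0$. Since $\varepsilon-\alpha/2<-1/q$, this contradicts $N\in L^q(t_1,T_*)$.
\end{proof}

Now suppose that $\nabla\theta\in L^q_tW^{s,q}_x$ near $(0,T_*)$, with $0\leq s<1$ and $(1+s)q>4$. Then $q>2$, and we can choose
\[
    \frac2q<\alpha<\min\Big\{1,\ 1+s-\frac2q\Big\}.
\]
By the Sobolev embedding in the plane, $\theta\in L^q_tC^\alpha_x$ near $(0,T_*)$. Since $\theta(0,t)=0$ for $t<T_*$, this contradicts Proposition~\ref{prop:disc}. The proof of Theorem~\ref{thm:sharp} is complete. \qed

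\begin{remark}
Since $\theta(\cdot,t)\leq\theta(\cdot,T_*)$ for $t<T_*$, and $\theta(0,T_*)=0$, Proposition~\ref{prop:disc} also shows that $\theta(\cdot,T_*)$ is not H\"older continuous. Exceptional times are therefore unavoidable in Corollary~\ref{cor:holder}(i).
\end{remark}

\end{document}
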